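\documentclass{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\def\epsilon{\varepsilon}

\begin{document}

\title{Arnold diffusion for generic analytic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle on the flat two-torus driven by a time-periodic potential $\epsilon V(x,t)$. For a generic real-analytic $V$ and an open dense set of small $\epsilon$, we prove that there are motions whose velocity changes by an amount independent of $\epsilon$. For $\epsilon=1$ and a generic real-analytic $V$, we prove that there are motions with unbounded velocity. Both results come from a converse KAM criterion, which shows that the obstructions to diffusion are exceptional without any estimate on the splitting of separatrices.
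\end{abstract}
\maketitle

\section{Introduction}

\noindent A particle moves on the torus $\TT^2=\RR^2/\ZZ^2$ according to
\begin{equation}\label{main}
\ddot x=-\epsilon\nabla V(x,t),
\end{equation}
where $V$ is $1$-periodic in time. This is a nearly integrable Hamiltonian system with two and a half degrees of freedom. It is a priori stable, meaning that it has no hyperbolicity at $\epsilon=0$.

We are interested in motions whose velocity changes by an amount that does not tend to zero with $\epsilon$. Arnold \cite{arnold} found such motions in an analytic example and conjectured that they occur in the general case.

For convex systems and perturbations of class $C^r$, generic diffusion was announced by Mather \cite{mather04}. It was proved by Bernard, Kaloshin and Zhang \cite{bkz} along a segment of a resonance, and in stronger forms by Cheng \cite{cheng} and by Kaloshin and Zhang \cite{kz}. These proofs use perturbations with small support. They give no genericity in a space of analytic functions, since a ball of such a space is nowhere dense in $C^r$.

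In the analytic class there are a priori stable examples, such as \cite{zhang}, and there are generic results when the hyperbolicity is given in advance. Gelfreich and Turaev \cite{gt} treat maps that have a normally hyperbolic cylinder with a transverse homoclinic cylinder. Chen and de la Llave \cite{cl} and Delshams and Zhang \cite{dz} treat small perturbations of a fixed a priori unstable system. In \eqref{main} neither a transverse homoclinic cylinder nor a small coupling parameter is available, and the splitting of separatrices is expected to be exponentially small. To our knowledge, generic diffusion for analytic a priori stable systems has remained open.

We prove it for \eqref{main}. The result, Theorem \ref{teo_main}, is an analytic counterpart of the theorem in \cite{bkz} for this equation, and only the potential is perturbed.

The same proof settles a second question. For $\epsilon=1$, smooth $V$ and $x\in\TT$, every motion has bounded velocity \cite{levi}. On $\TT^2$ with a generic Riemannian metric, Mather's acceleration theorem gives unbounded velocities for generic $V$; see \cite{bt,dls00}. Its proofs need a hyperbolic closed geodesic, so they exclude the flat metric. Theorem \ref{teo_unb} covers the flat case.

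Our starting point is the converse KAM scheme used by Mar\`o \cite{maro} for a bouncing ball, which goes back to \cite{mather84,mp} and was recently applied in \cite{lm,sorrentino}. Orbits on an invariant curve minimise the action, and the second variation bounds the slope of the curve. If minimality can be contradicted, there is no curve, and a theorem of Birkhoff gives diffusion.

In our problem the invariant curves lie in a hyperbolic cylinder, and many of them survive. What we exclude is an invariant curve together with an unbounded continuum of minimising homoclinic orbits. Bernard's forcing theory \cite{bernard} then takes the place of Birkhoff's theorem.

The main difficulty is that an analytic perturbation cannot be kept away from the cylinder. It moves the invariant curves, possibly by much more than its own size. We show that, if the continuum is present, a minimising homoclinic orbit can be reached from every point of the curve in a bounded number of steps. A maximum principle then eliminates the curve from the comparison between two potentials, and only three real numbers remain. Four parameters are therefore enough to destroy the continuum.

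The idea of comparing invariant curves for different parameters through areas comes from \cite{gt}. Dimension counts of this kind appear in \cite{cy,bc}, and the variational setting of Section \ref{sec:diff} follows \cite{bernard,bkz}.

Section \ref{sec:statement} contains the statements. In Section \ref{sec:twist} we prove the converse KAM criterion, and in Section \ref{sec:appl} we apply it along a resonance. Section \ref{sec:diff} produces the diffusive orbits, and Section \ref{sec:concl} discusses the limits of the results.

\section{Statement of the problem and main results}\label{sec:statement}

We call a Banach space $\cB$ of real functions on $\TT^2\times\TT$ \emph{admissible} if it embeds continuously in $C^{10}$ and contains the trigonometric polynomials as a dense subspace. The main example is the space of real functions that extend holomorphically to a complex strip of given width and continuously to its closure, with the supremum norm. The spaces $C^r$ with integer $r\ge10$ are also admissible. A property is \emph{generic} if it holds on a residual set.

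Given $V\in\cB$, write
\[
Z_V(x_1)=\int_0^1\!\!\int_0^1V(x_1,x_2,t)\,dx_2\,dt .
\]
Let $\mathcal O$ be the set of $V$ such that $Z_V$ attains its maximum at a single point, which is non-degenerate. This set is open. It is also dense, as one sees by adding a small multiple of $\cos2\pi(x_1-x_1^*)$, where $x_1^*$ is a maximum point.

\begin{theorem}\label{teo_main}
Let $\cB$ be admissible.
\begin{itemize}
\item[(i)] For each $V_0\in\mathcal O$ there are a neighbourhood $\mathcal U$ and an integer $Q\geq1$ with the following property. If $[\omega_0,\omega_1]$ contains no rational number with denominator at most $Q$, then there is $\epsilon_0>0$ such that, for every $\epsilon\in(0,\epsilon_0)$ and all $V$ in an open dense subset of $\mathcal U$, equation \eqref{main} has a solution with
\[
|\dot x(t_0)-(0,\omega_0)|<\sqrt\epsilon,\qquad |\dot x(t_1)-(0,\omega_1)|<\sqrt\epsilon
\]
for some $t_0<t_1$.
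\item[(ii)] For generic $V\in\cB$ there are $\ell>0$ and $\epsilon_0>0$ such that, for all $\epsilon$ in an open dense subset of $(0,\epsilon_0)$, equation \eqref{main} has a solution with $|\dot x(t_1)-\dot x(t_0)|>\ell$ for some $t_0<t_1$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{teo_unb}
Let $\cB$ be admissible. For generic $V\in\cB$, the equation $\ddot x=-\nabla V(x,t)$ has a solution with $\sup_{t>0}|\dot x(t)|=\infty$.
\end{theorem}

\section{Twist maps with jumps and destruction of invariant curves}\label{sec:twist}

Fix $\tau\in[1,2]$ and $I_*\in\RR$, and let
\[
\Omega=\{(\theta,\theta')\in\RR^2:\ |\theta'-\theta-\tau I_*|\le\tau\}.
\]
Let $h\in C^2(\Omega)$ satisfy $h(\theta+1,\theta'+1)=h(\theta,\theta')$. Suppose that its first and second derivatives differ from those of $(\theta'-\theta)^2/2\tau$ by at most $\eta$. For small $\eta$, the equations $y=-h_1(\theta,\theta')$, $y'=h_2(\theta,\theta')$ define an exact symplectic twist map $f(\theta,y)=(\theta',y')$. Subscripts of $h$ denote partial derivatives.

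We begin with the slope estimate of \cite{mp,maro}, in the form that we need.

\begin{lemma}\label{slope}
Let $y=g(\theta)$ be a periodic Lipschitz graph invariant under $f$, with $|g-I_*|\le1/2$. Let $\varphi$ be the lifted circle map induced on it, and let $u$ be a primitive of $g$. If $\eta$ is small, then $|g'|\le C\sqrt\eta$ almost everywhere, with $C$ absolute. Moreover, there is $\alpha\in\RR$ such that
\begin{equation}\label{cal1}
u(\theta)+h(\theta,\theta')-u(\theta')\ge\alpha\quad\text{on }\Omega,
\end{equation}
with equality when $\theta'=\varphi(\theta)$.
\end{lemma}

\begin{proof}
The map $\varphi$ is increasing and bi-Lipschitz, and
\[
h_2(\varphi^{-1}(\theta),\theta)+h_1(\theta,\varphi(\theta))=0 .
\]
Differentiating, we obtain
\[
\varphi'(\theta)+\frac1{\varphi'(\varphi^{-1}(\theta))}\le2+C\eta\quad\text{a.e.}
\]
Hence both the essential supremum and the essential infimum of $\varphi'$ satisfy $d+1/d\le2+C\eta$. Thus $\varphi'=1+O(\sqrt\eta)$, and $g'=-h_{11}-h_{12}\varphi'=O(\sqrt\eta)$.

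The function $u(\theta)+h(\theta,\varphi(\theta))-u(\varphi(\theta))$ has zero derivative, so it equals a constant $\alpha$. For fixed $\theta'$, the left side of \eqref{cal1} is convex in $\theta$ and is critical at $\varphi^{-1}(\theta')$.
\end{proof}

We now allow a second kind of move. Let $\cJ$ be a set of triples $(\theta,\xi,\theta')$, called \emph{jumps}, where $\theta,\theta'\in\RR$ and $\xi$ is a label. Let $G:\cJ\rightarrow\RR$ be their cost. We assume that $|\theta'-\theta|\le R$ on both $\Omega$ and $\cJ$.

A \emph{calibration} of $(h,G)$ consists of a continuous function $u$ and numbers $\kappa,\alpha,\mu$ such that $u(\theta+1)=u(\theta)+\kappa$, inequality \eqref{cal1} holds, and
\begin{equation}\label{cal2}
u(\theta)+G(\theta,\xi,\theta')-u(\theta')\ge\mu\quad\text{on }\cJ .
\end{equation}
A \emph{tight chain} of length $m\geq0$ is a sequence $\theta_0,\dots,\theta_m$ followed by a jump $(\theta_m,\xi,\theta_{m+1})$, such that each of the $m$ steps gives equality in \eqref{cal1} and the jump gives equality in \eqref{cal2}.

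The next result is the necessary condition on which everything rests. The functions $u$ and $\tilde u$ do not appear in its conclusion.

\begin{theorem}\label{compare}
Let $(u,\kappa,\alpha,\mu)$ calibrate $(h,G)$, and let $(\tilde u,\tilde\kappa,\tilde\alpha,\tilde\mu)$ calibrate $(\tilde h,\tilde G)$, on the same sets $\Omega$ and $\cJ$. Let $\cJ_0\subset\cJ$. Suppose that, for the first calibration, every $\theta_0\in\RR$ starts a tight chain of length at most $n$ whose jump lies in $\cJ_0$. Then
\[
\sup_{\cJ_0}(\tilde G-G)+n\sup_\Omega|\tilde h-h|\ge-(n+1)R|\tilde\kappa-\kappa|-n|\tilde\alpha-\alpha|-|\tilde\mu-\mu| .
\]
\end{theorem}

\begin{proof}
Put $w=\tilde u-u$. The function $w(\theta)-(\tilde\kappa-\kappa)\theta$ is periodic. Let $\theta_0$ be one of its minimum points, and take the tight chain from $\theta_0$. Along this chain, add up the inequalities for the second calibration and subtract the equalities for the first. This gives
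\begin{multline*}
\sum_{j<m}(\tilde h-h)(\theta_j,\theta_{j+1})+(\tilde G-G)(\theta_m,\xi,\theta_{m+1})\\
\ge w(\theta_{m+1})-w(\theta_0)+m(\tilde\alpha-\alpha)+\tilde\mu-\mu .
\end{multline*}
By the choice of $\theta_0$, we have $w(\theta_{m+1})-w(\theta_0)\ge(\tilde\kappa-\kappa)(\theta_{m+1}-\theta_0)$. Finally, $|\theta_{m+1}-\theta_0|\le(n+1)R$.
\end{proof}

To turn this condition into a generic statement, consider an open subset $\cW$ of a normed space $\mathcal X$, and a Banach space $\cB$ embedded continuously and densely in $\mathcal X$. Suppose that each $W\in\cW$ determines a pair $(h_W,G_W)$, and that for some $L>0$
\begin{equation}\label{lip}
\sup|h_W-h_{\tilde W}|+\sup|G_W-G_{\tilde W}|\le L\|W-\tilde W\|_{\mathcal X}.
\end{equation}
Fix $U_1,\dots,U_4\in\mathcal X$. For $s\in\RR^4$ write $s\cdot U=\sum s_kU_k$ and $|s|=\max|s_k|$. Assume that $h_{W+s\cdot U}=h_W$ whenever both sides are defined. Let $\cJ_i(W)$ be the set of jumps at which
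\begin{equation}\label{cheaper}
G_{W+s\cdot U}\le G_W-|s|/2\quad\text{whenever }s_i=|s|\text{ and }W+s\cdot U\in\cW .
\end{equation}

\begin{theorem}\label{meagre}
Fix an integer $n$. Let $E$ be the set of $W\in\cW\cap\cB$ that have a calibration with $|\kappa|,|\alpha|,|\mu|\le n$ and with the following property: for each $i=1,\dots,4$, every $\theta_0$ starts a tight chain of length at most $n$ whose jump lies in $\cJ_i(W)$. Then $E$ is nowhere dense in $\cW\cap\cB$, for the topology of $\cB$.
\end{theorem}

\begin{proof}
Choose $\hat U_k\in\cB$ with
\[
\sum_k\|\hat U_k-U_k\|_{\mathcal X}\le\frac1{4L(n+1)} .
\]
For each $W\in E$ choose a calibration as in the statement, and put $\pi(W)=(\kappa,\alpha,\mu)$. Suppose that the closure of $E$ contains a ball with centre $W_0\in\cW$.

Let $W,\tilde W\in E$ be close to $W_0$, and write $\tilde W=W+s\cdot\hat U+Y$ with $s$ small. Exchanging $W$ and $\tilde W$ if necessary, we may assume that $s_i=|s|$ for some $i$. We apply \eqref{lip} to $\tilde W$ and $W+s\cdot U$. With $r=|s|/(4(n+1))+L\|Y\|_{\mathcal X}$, this gives
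\[
\sup|h_{\tilde W}-h_W|\le r,\qquad \sup_{\cJ_i(W)}(G_{\tilde W}-G_W)\le r-|s|/2 .
\]
Theorem \ref{compare} now yields
\begin{equation}\label{cone}
|s|\le C\big(|\pi(\tilde W)-\pi(W)|+\|Y\|_{\mathcal X}\big),
\end{equation}
where $C$ depends only on $n$, $R$ and $L$.

For each $s$ in a small cube of $\RR^4$, take a sequence in $E$ that tends to $W_0+s\cdot\hat U$ and along which $\pi$ converges. Call the limit $\pi_s\in\RR^3$. By \eqref{cone}, $|s-s'|\le C|\pi_s-\pi_{s'}|$. The cube is then a Lipschitz image of a subset of $\RR^3$, which is impossible.
\end{proof}

\begin{remark}
The functions $U_k$ will be bump functions. Their analytic approximations $\hat U_k$ do change the twist map. This is harmless because they are chosen after $n$, and because the inequality in Theorem \ref{compare} is linear in the perturbation.
\end{remark}

\section{Applications to the resonant cylinder}\label{sec:appl}

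Both main theorems reduce to the following setting. Let $M$ be the quotient of $\RR^2$ by the lattice generated by $(0,1)$ and $e=(b,\sigma)$, where $b>0$. Write $x=(q,\theta)$ and $p=(p_1,p_2)$, and consider
\[
H=\tfrac12|p|^2+W(x,t),\qquad W\in\mathcal X:=C^{10}(M\times\RR/T\ZZ),\qquad 0<T\le1 .
\]
In this section and the next, $\cB\subset\mathcal X$ is admissible in the same sense as before.

Fix $K>0$ and a $b$-periodic function $Z(q)$ of class $C^{10}$ with $Z(0)=0$, $Z''(0)<0$ and $Z<0$ outside $b\ZZ$. Put
\[
S(q)=\Big|\int_0^q\sqrt{-2Z}\,\Big| .
\]
Given a compact interval $J$ and $\delta>0$, let $\cW$ be the open convex set of $W\in\mathcal X$ such that
\begin{equation}\label{hyp}
\sup_t\|W(\cdot,t)\|_{C^{10}(M)}<K,\qquad
\sup\Big\|\int_{t_1}^{t_2}(W-Z)(q,\theta+It,t)\,dt\Big\|_{C^{10}(M)}<\delta .
\end{equation}
The second supremum is taken over $I\in J$ and $|t_2-t_1|\le1$.

We write $o(1)$ for quantities that tend to zero with $\delta$, uniformly in $T$, $J$ and $W\in\cW$. From now on $\delta$ is small, depending only on $M$, $Z$ and $K$.

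Cutting time into intervals of length $\sqrt\delta$, we deduce from \eqref{hyp} that
\begin{equation}\label{aver}
\int_{t_1}^{t_2}(W-Z)(x(t),t)\,dt=o(1)
\end{equation}
when $I\in J$ and both $|\dot x-(0,I)|$ and $t_2-t_1$ are bounded. The same argument applies to the derivatives of $W$. Together with Gronwall's inequality, it gives the usual averaging statement: for bounded times and bounded $|p-(0,I)|$, the flow is $o(1)$-close in $C^8$ to that of $\frac12|p|^2+Z(q)$.

To avoid boundaries, we construct invariant manifolds for the Hamiltonian
\[
\tfrac12|p|^2+Z+\rho(p_2)(W-Z).
\]
Here $\rho$ is a cut-off function with uniformly bounded derivatives, equal to $1$ within distance $4$ of $J$ and to $0$ beyond distance $5$. The averaging statement holds for this Hamiltonian for every $p_2$. It coincides with $H$ along all the orbit segments used below.

The averaged system is the product of a pendulum and a rotor. Its cylinder $\{q=p_1=0\}$ is normally hyperbolic of every order, with constants independent of $p_2$. The next lemma is the standard persistence theorem for such a cylinder and its foliations \cite{fenichel,hps}, together with the symplectic properties proved in \cite{dls08}.

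\begin{lemma}\label{nhic}
There is a $T$-periodic family of cylinders $\Lambda_t$, invariant under the flow, with the following properties.
\begin{itemize}
\item Each $\Lambda_t$ is a graph over $(\theta,p_2)$, $o(1)$-close in $C^4$ to $\{q=p_1=0\}$. The family contains every orbit that stays for all times in a fixed neighbourhood of $\{q=p_1=0\}$.
\item The unstable and stable manifolds of $\Lambda_t$ are foliated by curves, the fibres of the points of $\Lambda_t$. Up to $|q|=3b/4$, the fibres are graphs over $q$. They are jointly $o(1)$-close in $C^4$ to the curves $p_1=\pm S'(q)$ with $(\theta,p_2)$ constant.
\item On either manifold, the symplectic form is the pull-back, along the fibres, of its restriction to $\Lambda_t$.
\item Along a family $W+sU$ with $\|U\|_{\mathcal X}\le1$, all these objects are $C^4$ in $s$, with bounds independent of $W$ and $U$.
\end{itemize}
\end{lemma}

The last assertion follows by adjoining $s$ as a central variable. Below, fibres are always restricted to the range described in the lemma.

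Write $\Lambda=\Lambda_0$ and let $F:\Lambda\rightarrow\Lambda$ be the period map. Choose an integer $N$ with $\tau=NT\in[1,2]$, and put $f=F^N$.

Fix $I_*\in\frac14\ZZ$ within distance $1$ of $J$. On the part of $\Lambda$ where $|p_2-I_*|\le2$, let $\chi$ be the integral of $p\,dx$ along the lines $\theta=\mathrm{const}$, starting from $p_2=I_*$. Then $p\,dx-d\chi=y\,d\theta$, where $y$ is $o(1)$-close to $p_2$ in $C^2$. In the coordinates $(\theta,y)$, the map $f$ has a generating function $h$ as in Section \ref{sec:twist}, with $\eta=o(1)$.

We need two more generating functions. For $t\in[\tau,4\tau]$, consider the orbit in the cylinder that passes through $(\theta_0,y_0)$ at time $0$, and a point $(x,p)$ of its unstable fibre at time $t$. For the averaged system we would have $\theta=\theta_0+ty_0$. Hence $(\theta_0,x,t)$ are coordinates on the set of these configurations, in the domain
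\[
|q|\le3b/4,\qquad|\theta-\theta_0-tI_*|\le t .
\]
By Lemma \ref{nhic}, the form $p\,dx-H\,dt-y_0\,d\theta_0$ is closed there. Let $G^-(\theta_0;x,t)$ be a primitive.

Similarly, consider the orbit through $(\theta_1,y_1)$ at time $5\tau$, translate it by $e$, and take a point $(x,p)$ of its stable fibre at time $t$. Let $G^+(x,t;\theta_1)$ be a primitive of $y_1\,d\theta_1-p\,dx+H\,dt$ on the domain
\[
|q-b|\le3b/4,\qquad|\theta_1+\sigma-\theta-(5\tau-t)I_*|\le5\tau-t .
\]
At each fixed $t$, the first and second derivatives of $G^-$ and $G^+$ are $o(1)$-close to those of
\begin{equation}\label{model}
S(q)+\frac{(\theta-\theta_0)^2}{2t}\qquad\text{and}\qquad S(q-b)+\frac{(\theta_1+\sigma-\theta)^2}{2(5\tau-t)} .
\end{equation}
The flow is exact symplectic, so $h$ and $G^\pm$ are invariant under the simultaneous translation of their angles by $1$. We normalise each of them to vanish at a fixed point of its domain, chosen with $q=0$ for $G^-$ and with $q=b$ for $G^+$.

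Our jumps are the triples $(\theta_0,\xi,\theta_1)$, with $\xi=(\theta,t)$ and $2\tau\le t\le3\tau$, for which
\[
G(\theta_0,\xi,\theta_1)=G^-(\theta_0;b/2,\theta,t)+G^+(b/2,\theta,t;\theta_1)
\]
is defined. The last assertion of Lemma \ref{nhic} and the convexity of $\cW$ give \eqref{lip}, with a constant that may depend on $I_*$.

Fix $\beta\in(0,b/4)$ so small that the separatrix of the pendulum crosses the \emph{slab} $b/2-\beta<q<b/2$ in time less than $1/2$.

\begin{lemma}\label{bump}
Let $U$ be supported in the slab, and let $W,W+U\in\cW$. Then $h_{W+U}=h_W$. For every jump with $|y_0-I_*|\le1/2$,
\[
G_{W+U}(\theta_0,\xi,\theta_1)\le G_W(\theta_0,\xi,\theta_1)-\int_{t-1}^tU(x(t'),t')\,dt' ,
\]
where $x(\cdot)$ is the orbit for $W$, on the unstable manifold, determined by $\theta_0$ and $\xi$.
\end{lemma}

\begin{proof}
The perturbation does not change the cylinder. Nor does it change $G^-$ for $|q|\le b/2-\beta$, or $G^+$ for $b/2\le q\le b$.

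As a function of $(x,t)$, $G^-_W$ solves the Hamilton--Jacobi equation, and $x(\cdot)$ is one of its characteristics. Its increment along $x(\cdot)$ therefore equals $\int(\frac12|\dot x|^2-W)$. The function $G^-_{W+U}$ solves the perturbed equation, so its increment along the same curve is at most $\int(\frac12|\dot x|^2-W-U)$. The two functions agree at time $t-1$.
\end{proof}

By an \emph{invariant curve} we now mean an $F$-invariant Lipschitz graph $\Gamma\subset\Lambda$ over $\theta\in\TT$, on which $|p_2-I|\le1/8$ for some $I\in J$. Choose $I_*$ with $|I-I_*|\le1/8$. Let $\varphi_1$ be the lifted circle map induced by $F$, and let $\varphi=\varphi_1^N$, $u$ and $\alpha$ be as in Lemma \ref{slope}. Define
\[
u^-(x,t)=\min_{\theta_0}\,[u(\theta_0)+G^-(\theta_0;x,t)],\qquad
u^+(x,t)=\max_{\theta_1}\,[u(\theta_1)-G^+(x,t;\theta_1)] .
\]
By the slope estimate and \eqref{model}, the first bracket is strictly convex and the second is strictly concave. Each has exactly one critical point, in the interior of its domain. Hence $u^\pm$ are $C^1$ solutions of the Hamilton--Jacobi equation. The graph of $\nabla u^-$ is the union of the unstable fibres of the orbits on $\Gamma$, and the graph of $\nabla u^+$ is the union of the stable fibres of the orbits on $\Gamma+e$.

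Since $F(\Gamma)=\Gamma$, the differentials $du^\pm$ are $1$-periodic in $\theta$ and $T$-periodic in $t$, and $u^\pm$ extend to all times. The two forms have the same periods, namely those of $p\,dx-H\,dt$ on the torus swept by $\Gamma$. Therefore
\[
B(\xi)=(u^--u^+)(b/2,\theta,t),\qquad\xi=(\theta,t),
\]
is periodic with respect to $\ZZ\times T\ZZ$. Let $\mu=\min B$, and let $\cZ\subset\RR^2$ be the set of minimum points. At these points the derivatives of $u^-$ and $u^+$ in $\theta$ and $t$ agree. So do their derivatives in $q$, which are positive and determined by the equation. Thus $\cZ$ corresponds to homoclinic orbits. Using the section $q=-b/2$ and the curve $\Gamma-e$, we define $\cZ'$ in the same way.

For $\xi\in\RR^2$, the point of the graph of $\nabla u^-$ over $(b/2,\xi)$ lies in the unstable fibre of one orbit on $\Gamma$. Let $\Theta(\xi)\in\RR$ be the angle of that orbit at time $0$. The function $\Theta$ is continuous, it is a homeomorphism in $\theta$ for fixed $t$, and
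\begin{equation}\label{phase}
\Theta(\theta+1,t)=\Theta(\theta,t)+1,\qquad\Theta(\theta,t-T)=\varphi_1(\Theta(\theta,t)).
\end{equation}
With $\kappa=u(1)-u(0)$, the quadruple $(u,\kappa,\alpha,\mu)$ calibrates $(h,G)$. Every $\xi\in\cZ$ with $2\tau\le t\le3\tau$ is the label of a jump from $\Theta(\xi)$ that gives equality in \eqref{cal2}.

Before applying Theorem \ref{meagre}, we remove two degeneracies by ordinary transversality.

\begin{lemma}\label{transv}
The following properties are generic in $\cW\cap\cB$.
\begin{itemize}
\item[(a)] No invariant curve has rational rotation number.
\item[(b)] Let $z\in\Lambda$ have $p_2$ within distance $1$ of $J$, and let $\zeta(z,t)$ be the point with $q=b/2$ on the unstable fibre of its orbit at time $t$. Then, for some $t\in[0,T]$, the point $\zeta(z,t)$ is on none of the stable fibres of $\Lambda_t+e$. The analogous statement holds for $q=-b/2$.
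\end{itemize}
\end{lemma}

\begin{proof}
Suppose that a solution passes only once through a small neighbourhood of $(x(t_0),t_0)$ in $M\times\RR/T\ZZ$. A perturbation $U$ supported there adds the arbitrary force $-\nabla U(x(t),t)$ to the linearised equation, for $t$ near $t_0$. The resulting first variation of $(x,p)$ at a later time is thus an arbitrary vector of $\RR^4$. The first variations used below are continuous in $U\in\mathcal X$, so they remain surjective when $U$ is restricted to trigonometric polynomials. This allows us to use the parametric transversality theorem in $\cB$, locally in finite-dimensional families.

(a) Distinct solutions cannot have the same position throughout a time interval. By Baire's theorem, every periodic orbit has a point as above, when taken with its minimal period. So does every heteroclinic or homoclinic orbit, and the point can be chosen off the limiting orbits. Hence, generically, periodic orbits do not have the multiplier $1$, and the stable and unstable manifolds of hyperbolic periodic orbits meet transversally.

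Suppose that $\Gamma$ has rational rotation number. At a periodic point of $\Gamma$, the linearised return map of $\Lambda$ preserves the right tangent cone of the graph, so it has a positive eigenvalue. Since it preserves area and $1$ is not a multiplier, the point is hyperbolic, both in $\Lambda$ and in the whole phase space. The periodic points of $\Gamma$ are therefore isolated, and the arcs between them consist of heteroclinic points. This contradicts transversality, which allows only countably many such points.

(b) Near $q=b/2$, the union of the stable fibres is a hypersurface $p_1=\Psi(q,\theta,p_2,t)$. Let $D(z,t)$ be the value of $p_1-\Psi$ at $\zeta(z,t)$, and consider
\[
(W,z)\longmapsto\big(D(z,T/4),D(z,T/2),D(z,3T/4)\big)\in\RR^3 .
\]
The three orbits reach the section at different times modulo $T$. A perturbation supported in the slab, just before one of these crossings, changes one component at an arbitrary rate and leaves the others fixed. The map is therefore a submersion. For generic $W$, its restriction to the two-dimensional cylinder is transverse to $0$, and so it omits this value.
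\end{proof}

We can now prove the main result of the section.

\begin{proposition}\label{propmain}
For generic $W\in\cW\cap\cB$, every invariant curve has irrational rotation number, and all the connected components of the associated sets $\cZ$ and $\cZ'$ are compact.
\end{proposition}

\begin{proof}
By symmetry it is enough to consider $\cZ$. Fix a countable family $\mathcal D$ of smooth functions with compact support in the slab, dense in the uniform norm among all such functions. Theorem \ref{meagre} and Lemma \ref{bump} give a nowhere dense set $E$ for each choice of $I_*$, of $n$ and of $U_1,\dots,U_4\in\mathcal D$. These are countably many sets. We show that $W$ belongs to one of them if it satisfies Lemma \ref{transv} and some $\cZ$ has a non-compact component.

Fix a point of that component. Let $C_r$ be the component, through this point, of the intersection of $\cZ$ with the closed disc of radius $r$ around it. The continuum $C_r$ reaches the boundary of the disc, and the intervals $\Theta(C_r)$ increase with $r$. Let $\cM\subset\RR$ be the lift of the unique minimal set of $\varphi_1$. It is perfect, and it is also the minimal set of $\varphi$.

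We claim that some $\Theta(C_r)$ contains a point of $\cM$ in its interior. Otherwise all these intervals lie in a set $\Delta$ that is either a point or the closure of a gap of $\cM$. The length of $\varphi_1^l(\Delta)$ then tends to zero as $|l|\rightarrow\infty$.

Since $\Theta$ is bounded on $\bigcup_rC_r$, this connected set is unbounded in $t$, say from above. By \eqref{phase}, for large $l$ and every $t\in[0,T]$, there is a point $(\theta,t)\in\cZ$ with $\Theta(\theta,t)\in\varphi_1^l(\Delta)$. Along a subsequence, $\varphi_1^l(\Delta)$ converges modulo $1$ to a point $\theta_*$. As $\cZ$ is closed, it contains the whole arc $\{\Theta=\theta_*,\ 0\le t\le T\}$. This contradicts Lemma \ref{transv}(b) and proves the claim.

Let $C$ be such a continuum. Choose four points of $\cM$ in the interior of $\Theta(C)$, lying on distinct orbits of $\varphi_1$ modulo $1$. Surround them by small closed intervals $\Delta_i\subset\Theta(C)$, and put
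\[
C^i=C\cap\Theta^{-1}(\Delta_i),\qquad i=1,\dots,4 .
\]
Since $C$ is bounded, \eqref{phase} shows that the projections of the $C^i$ to $\RR^2/(\ZZ\times T\ZZ)$ are pairwise disjoint when the intervals are small enough.

The orbits on the graph of $\nabla u^-$ cross the section $q=b/2$ transversally. Taking bump functions supported just before the section and near these projections, we find $U_1,\dots,U_4\in\mathcal D$ such that
\[
\int U_i\,dt\ge1,\qquad\Big|\int U_k\,dt\Big|\le\frac16\quad(k\ne i)
\]
along the passage through the slab of every such orbit arriving at $C^i$. By Lemma \ref{bump}, a jump from $\Theta(\xi)$ satisfies \eqref{cheaper} whenever its label $\xi$ is a translate of a point of $C^i$ by $\ZZ\times T\ZZ$.

It remains to construct the chains. Choose $l_0$ such that the time of every point of $C$ lies in $[(l+2)\tau,(l+3)\tau]$ for some integer $l$ with $|l|\le l_0$. The interior of $\Delta_i$ meets $\cM$. Hence there is $m_0$ such that, for all $i$ and all $\theta_0\in\RR$, we have $\varphi^m(\theta_0)\in\Delta_i+\ZZ$ for some $m\in[l_0,l_0+m_0]$.

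Take $\xi\in C^i+(\ZZ\times\{0\})$ with $\Theta(\xi)=\varphi^m(\theta_0)$, and let $l$ correspond to its time. The point $\xi'=\xi-(0,l\tau)$ belongs to $\cZ$, its time lies in $[2\tau,3\tau]$, and $\Theta(\xi')=\varphi^{m+l}(\theta_0)$. So the orbit of $\theta_0$ under $\varphi$, followed by the jump labelled $\xi'$, is a tight chain. Its length is at most $2l_0+m_0$, and its jump lies in $\cJ_i(W)$. Thus $W\in E$ for $n$ large enough.
\end{proof}

\section{Diffusive orbits}\label{sec:diff}

We now work with the Hamiltonian $H$ itself, without cut-off, and use weak KAM theory as presented in \cite{bernard}. Let $c\in\RR^2$ be a cohomology class. Actions are taken for the Lagrangian
\[
L_c=\tfrac12|\dot x|^2-c\cdot\dot x-W+\alpha_H(c),
\]
where $\alpha_H$ is Mather's function.

A \emph{weak KAM solution} $v(x,t)$ is a continuous function, $T$-periodic in $t$, with two properties. Its increment along any curve is at most the action, and every point is the end of a backward infinite curve along which equality holds. Curves along which equality holds are called \emph{calibrated}. Let $\cI(v)$ be the set of initial conditions, at time $0$, of the orbits calibrated for all times.

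The Ma\~n\'e set is the union of the sets $\cI(v)$. The Aubry set is their intersection, and it contains the Mather set. The Aubry set is partitioned into compact invariant \emph{static classes}. The rest of the Ma\~n\'e set consists of heteroclinic orbits between distinct static classes. On a finite covering of $M$, the Aubry set is the lift of the original one.

Let $P$ denote the Peierls barrier. If $X_0$ is in the Aubry set, then $P(X_0,\cdot)$ is a weak KAM solution vanishing at $X_0$. Its calibrated curves are backward asymptotic to the Aubry set. The heteroclinic orbits from the static class of $X_0$ to that of $X_1$ are calibrated by $P(X_0,\cdot)$. When there are only two classes, these orbits fill the set, outside the Aubry set, where
\begin{equation}\label{hetero}
P(X_0,\cdot)+P(\cdot,X_1)=P(X_0,X_1).
\end{equation}
The right side is the minimum of the left side.

A compact subset of a manifold is \emph{acyclic} if it has a neighbourhood whose first real homology maps to zero in that of the manifold. We use the following results of Bernard \cite[Introduction and Sections 7--9]{bernard}.

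\begin{theorem}\label{forcing}
There is an equivalence relation on cohomology classes, called mutual forcing, with the following properties.
\begin{itemize}
\item[(i)] Given a sequence of equivalent classes and a neighbourhood of the Mather set of each, there is an orbit that visits these neighbourhoods in order.
\item[(ii)] If the projection of $\cI(v)$ to $M$ is acyclic for every weak KAM solution $v$ of class $c$, then $c$ is interior to its equivalence class.
\item[(iii)] Suppose that, on a finite covering of $M$, the lift of $c$ has finitely many static classes, and at least two. Suppose also that, for each ordered pair of distinct static classes, the heteroclinic part of the Ma\~n\'e set from the first to the second has a compact subset that meets each of its orbits exactly once and has acyclic projection. Then $c$ is interior to its equivalence class.
\end{itemize}
\end{theorem}

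In (iii), orbits are those of the period map. We use the double covering $\hat M$ of $M$ given by the lattice generated by $(0,1)$ and $2e$. First we locate the minimising orbits.

\begin{lemma}\label{local}
Let $W\in\cW$ and $c=(0,I)$ with $I\in J$.
\begin{itemize}
\item[(a)] For each weak KAM solution $v$ on $M$, the set $\cI(v)$ lies in $\Lambda$ and satisfies $p=c+o(1)$. It is a Lipschitz graph over a closed subset of the circle of $\theta$.
\item[(b)] On $\hat M$, let $X_0$ be a point of the Aubry set near $q=0$. Then $P(X_0,\cdot)=S(q)+o(1)$ for $|q|\le b$. On the backward infinite curves calibrated by this function, $p=(S'(q),I)+o(1)$ whenever $|q|\le3b/4$. The time-reversed statement holds for $P(\cdot,X_1)$, with $X_1$ near $q=b$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the moving angle $\theta-It$. On intervals of length at least $1$, minimisers have velocity bounded in terms of $K$ and $M$, because their action over a unit time and their acceleration are bounded. Thus \eqref{aver} applies to them.

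Comparing minimising measures with the curve at rest at $q=0$, we get $\alpha_H(c)=I^2/2+o(1)$. For bounded times and velocities, the action of $L_c$ therefore differs by $o(1)$ from that of $\frac12|\dot x|^2-Z$. Put $d(q,q')=|\int_q^{q'}\sqrt{-2Z}|$.

Let $v$ be a weak KAM solution on $M$ or on $\hat M$. We can join two points by going to $q=jb$, turning slowly in $\theta$ there, and going on to the second point. Hence
\[
v(x',t')-v(x,t)\le d(q,jb)+d(jb,q')+o(1).
\]
In particular, $v$ has bounded oscillation, and it is within $o(1)$ of a constant $v_j$ on $\{q=jb\}$.

Given $\lambda>0$ and $\delta$ small enough, a calibrated curve can stay at distance more than $\lambda$ from $b\ZZ$ only for a time bounded in terms of $\lambda$. Following such a curve backwards, and then letting $\lambda$ tend to zero, we obtain
\begin{equation}\label{shape}
v=\min_j\,[v_j+d(jb,q)]+o(1).
\end{equation}
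As $\delta\rightarrow0$, calibrated segments of bounded length subconverge in $C^1$ to segments of the averaged system calibrated by the limit of \eqref{shape}.

On $M$ we may take all the $v_j$ equal. The limiting curves are then at rest at $q=0$, or move away from it along a separatrix. The latter cannot remain calibrated for all future times. Hence $q=o(1)$ and $p=c+o(1)$ along all the orbits of $\cI(v)$, and Lemma \ref{nhic} gives $\cI(v)\subset\Lambda$.

By Mather's graph theorem, $|p-p'|\le C|x-x'|$ on $\cI(v)$. The constant depends only on $K$ and $M$, since these control the semiconcavity of the action over a unit time. On $\Lambda$ we have $|q-q'|\le o(1)(|\theta-\theta'|+|p_2-p_2'|)$. The two inequalities prove (a).

For $v=P(X_0,\cdot)$ on $\hat M$, we have $v_0=o(1)$ and $v_1\le S(b)+o(1)$. A minimiser from $X_0$ to $\{q=b\}$ contains a passage from $|q|\le\lambda$ to $|q\mp b|\le\lambda$ that stays outside these neighbourhoods. This passage costs at least $S(b)-O(\lambda)-o(1)$. The two remaining pieces cost at least $-O(\lambda)-o(1)$, as one sees by applying \eqref{shape} to a solution lifted from $M$. So $v_1=S(b)+o(1)$, and (b) follows from \eqref{shape} and the convergence of calibrated segments.
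\end{proof}

\begin{proposition}\label{equiv}
There is $\delta>0$, depending only on $M$, $Z$ and $K$, such that for generic $W\in\cW\cap\cB$ all the classes $(0,I)$ with $I\in J$ are equivalent.
\end{proposition}

\begin{proof}
Let $W$ satisfy Proposition \ref{propmain}. Since $J$ is connected, it suffices to show that each $c=(0,I)$ with $I\in J$ is interior to its equivalence class.

If no $\cI(v)$ projects onto the whole circle of $\theta$, then each of their projections to $M$ is contained in a disc, and Theorem \ref{forcing}(ii) applies.

Otherwise, by Lemma \ref{local}(a), some $\cI(v)$ is an invariant curve $\Gamma$. Its rotation number is irrational, so it contains a single minimal set. The Aubry set is contained in $\Gamma$, and therefore it has a single static class. The Ma\~n\'e set then equals the Aubry set, and both equal $\Gamma$.

On $\hat M$, the Aubry set consists of $\Gamma$ and $\Gamma+e$. Each is contained in one static class, and Lemma \ref{local}(b) shows that the two classes are distinct. Choose $X_0$ on the first and $X_1$ on the second.

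We compare
\[
\tilde v=P(X_0,\cdot)+c\cdot x-\alpha_H(c)t
\]
with the function $u^-$ associated with $\Gamma$. Their differentials agree on the torus swept by $\Gamma$. After adding a constant, the difference $\tilde v-u^-$ is therefore periodic and vanishes on this torus.

The difference is non-increasing along the characteristics of $u^-$, which tend to the torus in the past. So it is non-positive. It is non-decreasing along the curves calibrated by $P(X_0,\cdot)$, as long as they stay in $|q|\le3b/4$. By Lemma \ref{local}(b), such a curve ending in $|q|\le2b/3$ stays there in the past, and so it also tends to the torus. Hence $\tilde v=u^-$ for $|q|\le2b/3$.

The same argument with time reversed identifies $u^+$. Consequently
\[
P(X_0,\cdot)+P(\cdot,X_1)=B+\mathrm{const}\quad\text{on }\{q=b/2\},
\]
and similarly on $\{q=-b/2\}$.

By Lemma \ref{local}(b), each heteroclinic orbit from $\Gamma$ to $\Gamma+e$ leaves $|q|<b/2$ exactly once. By \eqref{hetero}, the set of exit points on $\{q=b/2\}$ is either empty or the projection of $\cZ$ to $\RR^2/(\ZZ\times T\ZZ)$. The same holds for $\{q=-b/2\}$ and $\cZ'$.

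A compact component of $\cZ$ is disjoint from its non-trivial translates. Thus it has a compact, relatively open neighbourhood in $\cZ$ with the same property. It follows that the projection of $\cZ$ splits into finitely many disjoint compact sets, each of which lifts homeomorphically to $\RR^2$. Do the same for $\cZ'$.

Take the states at time $0$ of the heteroclinic orbits through these lifts. They form a compact set that meets each heteroclinic orbit exactly once. This set projects injectively to $\hat M$, because orbits calibrated for all times by the same solution do not cross. By construction, the inclusion of its projection in $\hat M$ lifts continuously to the universal covering. Such a lift extends to a neighbourhood, so the projection is acyclic.

Translation by $e$ gives the same property for the orbits from $\Gamma+e$ to $\Gamma$. Theorem \ref{forcing}(iii) concludes the proof.
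\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_main}]
After translating $x_1$ and subtracting a constant from the potential, we may assume that $Z=Z_{V_0}$ has its maximum $0$ at the origin. Take $M=\TT^2$ and $(q,\theta)=(x_1,x_2)$. In the time $t'=\sqrt\epsilon\,t$, equation \eqref{main} has Hamiltonian $H$ with
\[
W(x,t')=V(x,t'/\sqrt\epsilon),\qquad T=\sqrt\epsilon .
\]
Fix $K>\sup_t\|V_0(\cdot,t)\|_{C^{10}}+1$, and let $\delta<1$ be given by Proposition \ref{equiv}.

Choose a trigonometric polynomial $V_1$ that is $\delta/8$-close to $V_0$ in $C^{10}$, and let $Q\geq1$ bound its degree. Let $\mathcal U$ be a ball of $\cB$ around $V_0$ whose elements are $\delta/8$-close to $V_0$ in $C^{10}$. Put $J=[\omega_0/\sqrt\epsilon,\omega_1/\sqrt\epsilon]$.

In the second condition of \eqref{hyp}, replacing $V$ by $V_1$ and $Z$ by $Z_{V_1}$ makes an error of at most $\delta/2$. For $I=\omega/\sqrt\epsilon$, each remaining harmonic has frequency $(m\omega+l)/\sqrt\epsilon$, where $|m|,|l|\le Q$ and $(m,l)\ne(0,0)$. The numbers $m\omega+l$ are bounded away from zero on $[\omega_0,\omega_1]$, so these harmonics contribute $O(\sqrt\epsilon)$. Hence \eqref{hyp} holds throughout $\mathcal U$ when $\epsilon$ is less than some $\epsilon_0$.

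For each such $\epsilon$ and generic $V\in\mathcal U$, Proposition \ref{equiv} and Theorem \ref{forcing}(i) give an orbit that visits arbitrarily small neighbourhoods of the Mather sets at the two ends of $J$. By Lemma \ref{local}(a), $|p-c|<1$ on these sets. In the original time, these are the inequalities in (i). They define an open condition on $(V,\epsilon)$, which proves (i).

For (ii), cover $\mathcal O$ by countably many sets $\mathcal U$. For each of them, fix an interval as in (i) with $\omega_0<\omega_1$. A generic $V\in\mathcal U$ satisfies the conclusion of (i) for all rational $\epsilon<\epsilon_0$, and hence for an open dense set of $\epsilon$. Take $\ell=(\omega_1-\omega_0)/2$ and decrease $\epsilon_0$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_unb}]
Let $V_0$ be a trigonometric polynomial, and let $\bar V_0(t)$ be its spatial mean. Choose a primitive vector $k\in\ZZ^2$ longer than all the spatial frequencies of $V_0$. For $\nu>0$, put
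\[
V_1=V_0+\nu\cos(2\pi k\cdot x).
\]
The potentials $V_1$ obtained in this way are dense in $\cB$. It therefore suffices to prove the statement for generic $V$ in a neighbourhood of each of them.

In the coordinates
\[
q=\frac{k\cdot x}{|k|^2},\qquad\theta=\frac{k^\perp\cdot x}{|k|^2},
\]
the equation takes the form of Section \ref{sec:appl}, with $T=1$, $b=|k|^{-2}$ and
\[
W=\frac{V-\bar V_0-\nu}{|k|^2},\qquad Z(q)=\frac{\nu\,(\cos(2\pi q/b)-1)}{|k|^2}.
\]
For $V=V_1$, every harmonic of $W-Z$ has non-zero frequency in $\theta$. The integral in \eqref{hyp} is then $O(1/I)$ as $I\rightarrow\infty$.

Fix $K$ large enough, and let $\delta$ be given by Proposition \ref{equiv}. There are $I_0$ and a neighbourhood of $V_1$ on which \eqref{hyp} holds for every $J=[I_0,I_0+n]$. For generic $V$ in this neighbourhood, all the classes $(0,I_0+n)$ with $n\ge0$ are therefore equivalent. By Theorem \ref{forcing}(i) and Lemma \ref{local}(a), there is an orbit that visits the sets $\{|p_2-I_0-n|<1\}$ in order. Its velocity is unbounded.
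\end{proof}

\section{Conclusions}\label{sec:concl}

For a particle on the flat two-torus, we have shown that generic analytic time-periodic potentials produce Arnold diffusion of size independent of the perturbation parameter. We have also shown that they produce motions with unbounded velocity. The proof destroys the unbounded continua of minimising homoclinic orbits by comparing the actions of two nearby potentials. It never measures a splitting, and so it gives no estimate of the diffusion time.

The results are not the full form of Arnold's conjecture. As in \cite{bkz}, the orbits of Theorem \ref{teo_main} follow a resonant segment that avoids the strong double resonances, and the length $\ell$ depends on $V$. We have also treated only quadratic kinetic energy and two and a half degrees of freedom. The criterion of Section \ref{sec:twist} involves only a twist map of a cylinder and a family of jumps, so it may be of use along other resonant cylinders. Crossing strong double resonances in the analytic class would need further arguments.

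\end{document}
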